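\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\GL}{\widetilde{\mathrm{GL}}^+(2,\mathbb{R})}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Knum}{\mathrm{K}_{\mathrm{num}}}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
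\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\homdim}{homdim}
\DeclareMathOperator{\Gr}{Gr}

\title[t-structures on Kuznetsov components]{Classification of t-structures on Kuznetsov components of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all t-structures on the Kuznetsov component of a cubic threefold, quartic double solid, Veronese double cone or Gushel--Mukai threefold. Apart from the two trivial ones, every t-structure is bounded and is a single tilt of the heart of a Serre-invariant stability condition. The same holds for every admissible category with a negative definite Euler form of rank two and a Serre-invariant stability condition of global dimension less than three. As corollaries, these categories are indecomposable and their whole stability manifold is $\CC\times\HH$. The latter statement includes a conjecture of Fan, Liu and Ma.
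\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A stability condition on a triangulated category $\cD$, in the sense of Bridgeland \cite{Bri}, is a one-parameter family of bounded t-structures governed by a central charge. Stability conditions deform, so a connected component of the manifold $\Stab(\cD)$ can be explored from any one of its points. This gives no information on the other components. It gives even less on arbitrary t-structures, which have no central charge and need not be bounded. For instance, every semiorthogonal decomposition is a t-structure.

Curves provide the model for a complete answer. Gorodentsev, Kuleshov and Rudakov classified the bounded t-structures on the projective line and on elliptic curves \cite{GKR}, and the stability manifold of any smooth projective curve is connected and contractible \cite{Bri,Oka,Mac}. The folklore expectation that this persists in higher dimension is true for K3 surfaces of Picard rank one \cite{BB,Ouc}, but it fails for threefolds \cite{Nor}.

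The Kuznetsov component $\Ku(X)\subset\Db(X)$ of a cubic threefold, quartic double solid or Gushel--Mukai threefold lies between curves and surfaces. Its numerical Grothendieck group has rank two, and it is fractional Calabi--Yau of dimension $\frac53$ or $2$. It carries stability conditions \cite{BLMS} which are Serre-invariant \cite{PY,PR}, and the Serre-invariant ones form a single $\GL$-orbit \cite{JLLZ,FP}; see \cite{ALT} for uniqueness results on other hypersurfaces. Fan, Liu and Ma \cite{FLM} proved that this orbit is a connected component of $\Stab(\Ku(X))$, and that it consists exactly of the stability conditions of homological dimension at most two. Viewing $\Ku(X)$ as a noncommutative curve, they conjectured that there are no others.

Each of these uniqueness results assumes that the unknown stability condition is either compatible with the Serre functor or of small homological dimension. Such an assumption cannot be removed formally. By a theorem of Wu \cite{Wu}, the Kuznetsov component of a general cubic sevenfold, which is also of numerical rank two, has a stability manifold with infinitely many components.

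Our first theorem makes no assumption of this kind, and it requires neither a central charge nor boundedness. We call a t-structure \emph{trivial} if one of its two halves is zero.

\begin{theorem}[{Corollary \ref{cor-Ku}}]\label{intro-Ku}
Let $X$ be a cubic threefold, quartic double solid, Veronese double cone or Gushel--Mukai threefold. The non-trivial t-structures on $\Ku(X)$ are precisely the tilts of hearts of Serre-invariant stability conditions at torsion pairs. In particular, all of them are bounded.
\end{theorem}

The proof uses no geometry specific to $X$. It applies to the following class of noncommutative curves.

\begin{definition}\label{def-curve}
An admissible subcategory $\cD$ of the derived category of a smooth projective variety is a \emph{noncommutative curve of negative type} if $\Knum(\cD)$ has rank two, $\chi(v,v)<0$ for all $0\neq v\in\Knum(\cD)$, and $\cD$ has a stability condition $\sigma$ satisfying at least one of the following:
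\begin{enumerate}
\item[(a)] $\sigma$ is Serre-invariant and $\gldim(\sigma)<3$;
\item[(b)] $\gldim(\sigma)\le 2$.
\end{enumerate}
\end{definition}

Here $\gldim$ is the global dimension, recalled in Section \ref{sec-gldim}. Further examples come from very general cubic and Gushel--Mukai fourfolds and from general cubic fivefolds. After acting by $\GL$, we may assume that $\sigma=(Z,\cP)$ is \emph{normalized}, meaning that $|Z(v)|^2=-\chi(v,v)$ for all $v$.

\begin{theorem}[{Theorems \ref{thm-t} and \ref{thm-stab}, Corollary \ref{cor-sod}}]\label{intro-main}
Let $\cD$ be a noncommutative curve of negative type, with $\sigma$ normalized. Then the Serre functor raises all phases by a constant $d\in(1,3)$, and the following hold.
\begin{enumerate}
\item For every non-trivial t-structure on $\cD$, there is $\alpha\in\RR$ with
\[
\cP\bigl(>\alpha+\tfrac{d-1}{2}\bigr)\subset\cD^{\le0}\subset\cP(\ge\alpha).
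\]
Hence the non-trivial t-structures are precisely the tilts of the hearts $\cP((\psi,\psi+1])$, $\psi\in\RR$.
\item $\cD$ has no non-trivial semiorthogonal decomposition.
\item $\Stab(\cD)=\sigma\cdot\GL\cong\CC\times\HH$.
\end{enumerate}
\end{theorem}

Wu's example has $d=3$ and $\chi(v,v)=0$, so part (3) fails at the endpoint of this range.

\begin{corollary}[{Corollaries \ref{cor-Ku} and \ref{cor-all}}]
The conjecture of Fan, Liu and Ma holds. Moreover, $\Stab(\Ku(X))\cong\CC\times\HH$ for every Fano threefold $X$ of Picard rank one which has index two, or index one and genus at least six.
\end{corollary}

The usual tool for such problems is the weak Mukai lemma \cite{HMS,BB,FLM}. It needs an $\Ext^2$-vanishing between the two halves of a destabilizing triangle, which is why a bound on the homological dimension enters in \cite{FLM}. We work in the opposite direction. We take one object from each half of the unknown t-structure and filter both by the known stability condition. The vanishing of morphisms between them yields Morse-type inequalities for the Euler pairings of their Harder--Narasimhan factors (Proposition \ref{prop-morse}). If the t-structure were far from $\sigma$, these inequalities would forbid an interval of phases in each half. A semistable object with phase in both intervals would then have no truncation triangle.

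The inequalities hold in any rank, but the rest of the argument uses the sign of the Euler form. We do not determine the stability manifold for index one and genus at most five, where that form is indefinite of rank three; see Question \ref{question}.

\subsection*{Notation and conventions}
\begin{itemize}
\item We work over $\CC$, and all varieties are smooth and projective unless stated otherwise. The letter $\cD$ denotes an admissible subcategory of $\Db(Y)$ for such a variety $Y$, and $S$ denotes its Serre functor.
\item We put $\chi(E,F)=\sum_k(-1)^k\ext^k(E,F)$, where $\ext^k=\dim\Ext^k$. The lattice $\Knum(\cD)$ is the Grothendieck group modulo the kernel of $\chi$.
\item Stability conditions are taken with respect to $\Knum(\cD)$ and satisfy the support property. Semistable objects are non-zero. We abbreviate Harder--Narasimhan to HN.
\end{itemize}

\subsection{Plan of the paper}
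Section \ref{sec-Ku} lists the Kuznetsov components that we consider. Section \ref{sec-stab} fixes notation for t-structures and stability conditions and checks Definition \ref{def-curve} for these categories. In Section \ref{sec-pre}, we show that phases are dense, express the Euler form through phases, and prove the Morse-type inequalities. The main theorems are proved in Section \ref{sec-main}.

\section{Kuznetsov components}\label{sec-Ku}

Fano threefolds of Picard rank one, index two and degree $3$, $2$ and $1$ are, respectively, cubic threefolds, quartic double solids and Veronese double cones. The last ones are the sextic hypersurfaces in $\PP(1,1,1,2,3)$. For these threefolds, $\Ku(X)$ is defined by
\[
\Db(X)=\langle\Ku(X),\cO_X,\cO_X(1)\rangle .
\]
A Gushel--Mukai threefold comes with a map to $\Gr(2,5)$. If $\cE$ is the rank two bundle pulled back from the tautological subbundle, one defines
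\[
\Db(X)=\langle\Ku(X),\cO_X,\cE^\vee\rangle .
\]
For a Gushel--Mukai fourfold one removes $\cO_X(1)$ and $\cE^\vee(1)$ as well. For a cubic $n$-fold one removes $\cO_X,\dots,\cO_X(n-2)$.

In each case of the table below, $\Knum(\Ku(X))$ has rank two. The table gives the quadratic form $\chi(v,v)$ in a suitable basis and a relation satisfied by the Serre functor; see \cite{Kuz09,Kuz19,KP,AT,Liu}.
\[
\begin{array}{l|c|c}
X & \chi(v,v) & \text{Serre functor}\\ \hline
\text{cubic threefold} & -(x^2+xy+y^2) & S^3\cong[5]\\
\text{quartic double solid} & -(x^2+y^2) & S^2\cong[4]\\
\text{Gushel--Mukai threefold} & -(x^2+y^2) & S^2\cong[4]\\
\text{Veronese double cone} & -(x^2+xy+y^2) & S^3\cong[7]\\
\text{very general cubic fourfold} & -2(x^2+xy+y^2) & S\cong[2]\\
\text{very general Gushel--Mukai fourfold} & -2(x^2+y^2) & S\cong[2]\\
\text{general cubic fivefold} & -(x^2+xy+y^2) & S^3\cong[7]
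\end{array}
\]

\section{Bridgeland stability conditions}\label{sec-stab}

\subsection{t-structures}

We write a t-structure on $\cD$ as a pair $(\cU,\cV)=(\cD^{\le0},\cD^{\ge1})$ of strictly full subcategories. Thus $\cU[1]\subset\cU$, $\cV[-1]\subset\cV$, $\Hom(\cU,\cV)=0$, and every $G\in\cD$ fits into an exact triangle
\[
E\to G\to F,\qquad E\in\cU,\quad F\in\cV.
\]
It follows that $\cU$ consists of all objects with no non-zero morphism to $\cV$, and dually for $\cV$. The heart is $\cU\cap\cV[1]$. The t-structure is \emph{bounded} if every object lies in $\cU[-n]\cap\cV[n]$ for $n\gg0$.

A torsion pair in the heart of a bounded t-structure $(\cU_0,\cV_0)$ determines another bounded t-structure, called its \emph{tilt} \cite{HRS}. The tilts are exactly the t-structures $(\cU,\cV)$ such that
\begin{equation}\label{eq-tilt}
\cU_0[1]\subset\cU\subset\cU_0 ;
\end{equation}
see \cite[Lemma 1.1.2]{Pol}.

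\subsection{The stability manifold}

A stability condition $\sigma=(Z,\cP)$ consists of a homomorphism $Z\colon\Knum(\cD)\to\CC$ and a slicing $\cP$ such that $Z(E)\in\RR_{>0}\,e^{i\pi\phi}$ for $0\ne E\in\cP(\phi)$. Such an object is semistable of phase $\phi(E)=\phi$. The support property requires $\|[E]\|\le C|Z(E)|$ for all semistable $E$, with a fixed norm and a fixed constant $C$.

We write $\phi^+(E)$ and $\phi^-(E)$ for the largest and smallest phase of an HN factor of $E\neq 0$. For an interval $I$, the subcategory $\cP(I)$ consists of the objects all of whose HN factors have phase in $I$. For each $\psi\in\RR$, the pair $(\cP(>\psi),\cP(\le\psi))$ is a bounded t-structure with heart $\cP((\psi,\psi+1])$.

An element of $\GL$ is a pair $(M,f)$. Here $M\in\mathrm{GL}^+(2,\RR)$, and $f\colon\RR\to\RR$ is an increasing homeomorphism with $f(\phi+1)=f(\phi)+1$ and $Me^{i\pi\phi}\in\RR_{>0}\,e^{i\pi f(\phi)}$. It acts by $(Z,\cP)\cdot(M,f)=(M^{-1}\circ Z,\cP\circ f)$. This action preserves the semistable objects and the order of their phases.

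We need two results of Bridgeland.

\begin{theorem}[{\cite[Theorem 1.2, Lemmas 6.1 and 6.4]{Bri}}]\label{thm-bri}\leavevmode
\begin{enumerate}
\item The map $\Stab(\cD)\to\Hom(\Knum(\cD),\CC)$ which takes a stability condition to its central charge is a local homeomorphism.
\item Let $(Z,\cP)$ and $(Z,\cQ)$ be stability conditions with the same central charge. If there is $\epsilon<1$ with $\cQ(\psi)\subset\cP([\psi-\epsilon,\psi+\epsilon])$ for all $\psi$, then $\cP=\cQ$.
\end{enumerate}
\end{theorem}

\subsection{Serre-invariance and global dimension}\label{sec-gldim}

A stability condition $\sigma$ is \emph{Serre-invariant} if $S\cdot\sigma\in\sigma\cdot\GL$. Explicitly, there is $(M,f)\in\GL$ with
\begin{equation}\label{eq-serre}
S(\cP(\phi))=\cP(f(\phi))\quad\text{for all }\phi,\qquad Z\circ S=M\circ Z.
\end{equation}
This property is preserved by $\GL$. The \emph{global dimension} \cite{IQ} is
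\[
\gldim(\sigma)=\sup\{\phi(F)-\phi(E) : E,F\text{ semistable and }\Hom(E,F)\ne0\}.
\]
We write $\homdim(\sigma)\le n$ if $\Ext^{k}$ vanishes on $\cP((0,1])$ for all $k>n$. For an integer $n$, the condition $\gldim(\sigma)\le n$ says that $\Hom(E,F)=0$ whenever $\phi(F)>\phi(E[n])$. It is therefore preserved by $\GL$, and it implies $\homdim(\sigma)\le n$.

\begin{proposition}\label{prop-examples}
For every $X$ in the table of Section \ref{sec-Ku}, the category $\Ku(X)$ is a noncommutative curve of negative type.
\end{proposition}

\begin{proof}
There is a Serre-invariant stability condition $\sigma$ on $\Ku(X)$. For the threefolds, the stability conditions of \cite{BLMS} are Serre-invariant by \cite[Section 5]{PY} and \cite[Theorem 1.1]{PR}. For the fourfolds, stability conditions exist by \cite{BLMS,PPZ}, and they are Serre-invariant because $S\cong[2]$. For the fivefolds, see \cite{Liu}.

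It remains to show that $\gldim(\sigma)<3$. In each case $S^q\cong[p]$ with $p<3q$. Let $f$ be as in \eqref{eq-serre}, and let $\Phi\subset\RR$ be the closure of the set of phases of semistable objects. Then $f^q(\phi)=\phi+p$ on $\Phi$. If $f(\phi)\ge\phi+3$, iteration gives $f^q(\phi)\ge\phi+3q$. So $f(\phi)-\phi<3$ on $\Phi$, and since $\Phi/\ZZ$ is compact, the supremum is less than $3$. Finally, if $E,F$ are semistable and $\Hom(E,F)\neq0$, then $\Hom(F,SE)\ne0$, so that $\phi(F)\le f(\phi(E))$.
\end{proof}

\section{Preliminary results}\label{sec-pre}

\subsection{Phases and the Euler form}

In this subsection, $\cD$ and $\sigma=(Z,\cP)$ are as in Definition \ref{def-curve}. Since $\gldim(\sigma)<3$, a stable object $A$ has $\Ext^k(A,A)=0$ for $k\notin\{0,1,2\}$. Hence
\begin{equation}\label{eq-ext}
\ext^1(A,A)-\ext^2(A,A)=1-\chi(A,A)\ge2 .
\end{equation}

For the Fano threefolds in the table, the next lemma also follows from the non-emptiness results of \cite{LLPZ}. We give a direct proof that works in general.

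\begin{lemma}\label{lem-dense}
The phases of $\sigma$-semistable objects are dense in $\RR$. In particular, $Z\colon\Knum(\cD)_\RR\to\CC$ is an isomorphism.
\end{lemma}

\begin{proof}
Suppose that no phase lies in $(\psi-\epsilon,\psi+\epsilon)$, where $0<\epsilon<\frac12$. Put $\cA=\cP((\psi,\psi+1])$ and $\ell=\Im(e^{-i\pi\psi}Z)$. Every semistable $E\in\cA$ satisfies $\ell(E)\ge\sin(\pi\epsilon)|Z(E)|$. By the support property, the additive function $\ell$ has a positive lower bound on the non-zero objects of $\cA$. Thus $\cA$ has finite length.

Admissible subcategories of $\Db(Y)$ have classical generators, because $\Db(Y)$ has one \cite{BVdB}. Let $A_1,\dots,A_r$ be the distinct composition factors of the cohomology objects of a generator of $\cD$. The objects whose cohomology has only these factors form a thick subcategory, which must be $\cD$. So the $A_i$ are all the simple objects of $\cA$. They are $\sigma$-stable.

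The complexes on $Y$ with scalar endomorphisms and no negative self-extensions form a $\mathbb{G}_m$-gerbe over an algebraic space locally of finite type \cite{Lie}. At $A_1$, the tangent space is $\Ext^1(A_1,A_1)$ and obstructions lie in $\Ext^2(A_1,A_1)$ \cite{Lie,HT}. By \eqref{eq-ext}, the space has positive dimension there. We therefore obtain a connected smooth affine curve $T$ and a perfect complex on $Y\times T$ whose fibres $B_t$ satisfy $B_{t_0}\cong A_1$ at some point $t_0$, and $B_t\not\cong A_1$ for all but finitely many $t$.

Membership in $\cD$ is the vanishing of $\RHom(G,-)$ for a generator $G$ of the left orthogonal of $\cD$. By semicontinuity, a general $B_t$ lies in $\cD$ and satisfies
\begin{gather*}
\Hom(B_t,A_i[k])=\Hom(A_i,B_t[k])=0\quad\text{for all $i$ and all }k<0,\\
\Hom(B_t,A_i)=0\quad\text{for }i\ne1 .
\end{gather*}
The first line gives $B_t\in\cA$. The second shows that a simple quotient of $B_t$ can only be $A_1$. As $B_t$ and $A_1$ have the same numerical class, $\ell$ vanishes on the kernel of a surjection $B_t\to A_1$. Hence $B_t\cong A_1$, a contradiction.

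It follows that the image of $Z$ spans $\CC$ over $\RR$, which gives the last assertion.
\end{proof}

By Lemma \ref{lem-dense}, we can act by $\GL$ to arrange that $|Z(v)|^2=-\chi(v,v)$. From now on, $\sigma$ denotes this normalized stability condition.

\begin{lemma}\label{lem-euler}
There is a number $\gamma\in(0,1)$ with the following properties.
\begin{enumerate}
\item For all semistable objects $E$ and $F$,
\begin{equation}\label{eq-sine}
\chi(E,F)=\frac{|Z(E)|\,|Z(F)|}{\sin\pi\gamma}\,\sin\pi\bigl(\phi(F)-\phi(E)-\gamma\bigr).
\end{equation}
\item If $\sigma$ is Serre-invariant, then $S(\cP(\phi))=\cP(\phi+1+2\gamma)$ for all $\phi$, and $\gldim(\sigma)=1+2\gamma$.
\item In all cases, $\gldim(\sigma)<2+\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normalization determines the symmetric part of $\chi$, and a skew form on a plane is unique up to a scalar. Thus
\[
\chi(v,w)=-\Re\bigl(\overline{Z(v)}Z(w)\bigr)+\kappa\Im\bigl(\overline{Z(v)}Z(w)\bigr)
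\]
for some $\kappa\in\RR$. Defining $\gamma\in(0,1)$ by $\cot\pi\gamma=\kappa$ gives (1).

For (2), let $(M,f)$ be as in \eqref{eq-serre}. Since $S$ preserves $\chi$, the matrix $M$ is a rotation, so $f(\phi)=\phi+d$ for a constant $d$. For semistable $E$, we have $\Hom(E,SE)\neq0$ and $\Hom(E,F)\cong\Hom(F,SE)^\vee$. Therefore $\gldim(\sigma)=d$. The inequality $\phi(SE)<\phi(E[3])$ held before normalizing, and it is preserved by $\GL$. Thus $d<3$, and \eqref{eq-ext} gives $d\ge1$.

By \eqref{eq-sine} and Lemma \ref{lem-dense}, the identity $\chi(E,F)=\chi(F,SE)$ becomes
\[
\sin\pi(t-\gamma)=\sin\pi(d-t-\gamma)\qquad\text{for all }t\in\RR .
\]
So $d-2\gamma$ is an odd integer. As $1\le d<3$ and $0<\gamma<1$, this integer is $1$.

In case (a) of Definition \ref{def-curve}, part (3) follows from (2). In case (b), it holds because $\gldim(\sigma)\le2$.
\end{proof}

\subsection{Morse-type inequalities}

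The next statement holds for any stability condition on any admissible category.

\begin{proposition}\label{prop-morse}
Let $E,F\in\cD$ satisfy $\Hom(E,F[m])=0$ for all $m\le0$. Let $E_i$ and $F_j$ be their HN factors with respect to a stability condition $\sigma$, and put $w_{ij}=\phi(F_j)-\phi(E_i)$. If $c\in\RR_{>0}$ and $k\in\ZZ$ satisfy
\[
\gldim(\sigma)-1<c+k\le2,
\]
then
\[
\sum_{w_{ij}\ge c}\chi(E_i,F_j[k])\ge0 .
\]
\end{proposition}

\begin{proof}
Represent the HN factors by bounded below complexes of injective sheaves on $Y$, and build $E$ and $F$ from them as iterated cones. Then $E=\bigoplus_iE_i$ as a graded sheaf. Its differential is the sum of the differentials of the $E_i$ and of maps from each $E_i$ to factors of strictly larger phase. The same holds for $F$. Hence $\RHom(E,F)$ is computed by a complex
\[
C=\bigoplus_{i,j}\Hom^\bullet(E_i,F_j),
\]
whose differential is the sum of the differentials of the summands and of terms that strictly increase $w_{ij}$.

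The summands with $w_{ij}\ge c$ thus form a subcomplex $C'$. Both $C'$ and $C/C'$ have finite filtrations whose quotients are the corresponding complexes $\Hom^\bullet(E_i,F_j)$. The group $\Hom(E_i,F_j[m])$ vanishes unless $0\le w_{ij}+m\le\gldim(\sigma)$. Therefore
\begin{align}
H^m(C/C')&=0\quad\text{if }c+m\le0,\label{eq-low}\\
H^m(C')&=0\quad\text{if }c+m>\gldim(\sigma).\label{eq-high}
\end{align}
By \eqref{eq-high}, we have $H^m(C')=0$ for $m\ge k+1$. For $m\le k-1$, consider the exact sequence
\[
H^{m-1}(C/C')\to H^m(C')\to\Hom(E,F[m]).
\]
Here $c+m\le1$, so the left term vanishes by \eqref{eq-low}. Since $c>0$, we also have $m\le0$, so the right term vanishes too. Thus $C'$ has cohomology only in degree $k$, and the sum in the statement equals $\dim H^k(C')$.
\end{proof}

\section{A classification of t-structures}\label{sec-main}

Let $\cD$ be a noncommutative curve of negative type. We keep the normalized stability condition $\sigma=(Z,\cP)$ and the number $\gamma\in(0,1)$ of Lemma \ref{lem-euler}. Phases and HN factors refer to $\sigma$.

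\subsection{Proof of the main theorem}

We first combine the inequalities with the formula for the Euler form.

\begin{lemma}\label{lem-gap}
Let $E,F\in\cD$ satisfy $\Hom(E,F[m])=0$ for all $m\le0$. If $E_i$ and $F_j$ are any HN factors of $E$ and $F$, then $w_{ij}=\phi(F_j)-\phi(E_i)$ satisfies
\[
w_{ij}\le\gamma\qquad\text{or}\qquad w_{ij}\in\gamma+\ZZ .
\]
\end{lemma}

\begin{proof}
Suppose not, and let $w$ be the largest of the numbers $w_{ij}$ outside $\gamma+\ZZ$. Then $w>\gamma$. Let $k$ be the integer with
\[
1+\gamma<w+k<2+\gamma,
\]
and put $c=\min\{w,2-k\}$. From $w>\gamma$ we get $k\le1$, so $c>0$. Moreover, Lemma \ref{lem-euler}(3) gives
\[
\gldim(\sigma)-1<1+\gamma<c+k\le2 .
\]
Hence Proposition \ref{prop-morse} applies to $c$ and $k$.

Consider a pair with $w_{ij}\ge c$. By \eqref{eq-sine}, the number $\chi(E_i,F_j[k])$ is a positive multiple of $\sin\pi(w_{ij}+k-\gamma)$. If $w_{ij}\in\gamma+\ZZ$, it is zero. Otherwise $c\le w_{ij}\le w$, so $1<w_{ij}+k-\gamma<2$ and it is negative. The second case occurs for a pair with $w_{ij}=w$. The sum in Proposition \ref{prop-morse} is therefore negative, a contradiction.
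\end{proof}

The second alternative in Lemma \ref{lem-gap} is where the Euler pairing vanishes. To exclude it for a t-structure, we use the existence of truncations.

\begin{theorem}\label{thm-t}
Let $(\cU,\cV)$ be a t-structure on $\cD$ with $\cU\ne0$ and $\cV\neq0$. Then
\[
\alpha=\inf_{0\ne E\in\cU}\phi^-(E)\qquad\text{and}\qquad\beta=\sup_{0\ne F\in\cV}\phi^+(F)
\]
are finite, they satisfy $\alpha\le\beta\le\alpha+\gamma$, and
\begin{equation}\label{eq-squeeze}
\cP(>\beta)\subset\cU\subset\cP(\ge\alpha),\qquad\cP(<\alpha)\subset\cV\subset\cP(\le\beta).
\end{equation}
In particular, $(\cU,\cV)$ is bounded, and it is a tilt of $\cP((\psi,\psi+1])$ for every $\psi$ in the non-empty interval $[\beta-1,\alpha)$.
\end{theorem}

\begin{proof}
Lemma \ref{lem-gap} applies to every pair $E\in\cU$, $F\in\cV$.

\medskip
\textbf{Claim.} \emph{We have $\phi^+(F_0)-\phi^-(E_0)\le\gamma$ for all non-zero $E_0\in\cU$ and $F_0\in\cV$.}
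\medskip

Otherwise, this difference equals $\gamma+n$ for an integer $n\ge1$. Replacing $E_0$ by $E_0[n-1]\in\cU$, we may assume that
\[
\phi^-(E_0)=a,\qquad\phi^+(F_0)=a+1+\gamma
\]
for some $a\in\RR$. Applying Lemma \ref{lem-gap} to the pairs $(E,F_0)$ and $(E_0,F)$, we find:
\begin{enumerate}
\item[(i)] no $E\in\cU$ has an HN factor with phase in $(a,a+1)$;
\item[(ii)] no $F\in\cV$ has an HN factor with phase in $(a+\gamma,a+1+\gamma)$.
\end{enumerate}
By Lemma \ref{lem-dense}, there is a semistable object $G$ with $a+\gamma<\phi(G)<a+1$. Let $E\to G\to F$ be its truncation triangle. By (i), there is an exact triangle
\[
E'\to E\to E'',\qquad E'\in\cP(\ge a+1),\quad E''\in\cP(\le a).
\]
As $\Hom(E',G)=0$, the morphism $E\to G$ factors through some $u\colon E''\to G$. Put $G'=\cone(u)$. By the octahedral axiom, we have exact triangles
\[
G\to G'\to E''[1],\qquad E'[1]\to F\to G'.
\]
The first gives $G'\in\cP(\le a+1)$. Since $E'[1]\in\cP(\ge a+2)$, the second shows that every HN factor of $G'$ is an HN factor of $F$. By (ii), we get $G'\in\cP(\le a+\gamma)$. Hence the morphism $G\to G'$ is zero, and $u$ is a split epimorphism. Then $G$ is a direct summand of $E''\in\cP(\le a)$, which contradicts $\phi(G)>a$. This proves the claim.

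\medskip
The claim shows that $\alpha$ and $\beta$ are finite and that $\beta\le\alpha+\gamma$. By definition, $\cU\subset\cP(\ge\alpha)$ and $\cV\subset\cP(\le\beta)$. The other two inclusions in \eqref{eq-squeeze} follow by taking orthogonals. If $\beta<\alpha$, Lemma \ref{lem-dense} would give a semistable object in $\cU\cap\cV=0$. So $\alpha\le\beta$.

Boundedness follows from \eqref{eq-squeeze}. For $\beta-1\le\psi<\alpha$, we have $\cP(>\psi+1)\subset\cU\subset\cP(>\psi)$, which is \eqref{eq-tilt}.
\end{proof}

\begin{corollary}\label{cor-sod}
The category $\cD$ has no non-trivial semiorthogonal decomposition. In particular, it contains no phantom or quasi-phantom subcategory.
\end{corollary}

\begin{proof}
If $\cD=\langle\cD_1,\cD_2\rangle$, then $(\cD_2,\cD_1)$ is a t-structure whose halves are invariant under all shifts. It is not bounded, so it is trivial by Theorem \ref{thm-t}.
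\end{proof}

\subsection{The whole stability manifold}

\begin{theorem}\label{thm-stab}
We have $\Stab(\cD)=\sigma\cdot\GL\cong\CC\times\HH$. Every stability condition on $\cD$ is Serre-invariant, and $S(\cP(\phi))=\cP(\phi+d)$ for all $\phi$, where $d=1+2\gamma$.
\end{theorem}

\begin{proof}
Let $\tau=(W,\cQ)$ be a stability condition on $\cD$. For $\psi\in\RR$, let $\alpha(\psi)$ and $\beta(\psi)$ be the numbers that Theorem \ref{thm-t} attaches to the t-structure $(\cQ(>\psi),\cQ(\le\psi))$. The function $\alpha$ is non-decreasing, and \eqref{eq-squeeze} gives
\begin{equation}\label{eq-window}
\cP\bigl((\beta(\psi),\alpha(\psi'))\bigr)\subset\cQ\bigl((\psi,\psi']\bigr)\qquad\text{for }\psi<\psi'.
\end{equation}

\medskip
\textbf{Claim.} \emph{Suppose that $W=Z$ or $W=\overline Z$, and put $\varepsilon=1$ or $\varepsilon=-1$ accordingly. Then there is an integer $n$, which is even if $\varepsilon=1$, such that}
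\[
\alpha(\psi)\le\varepsilon\psi+n\le\beta(\psi)\qquad\text{for all }\psi\in\RR.
\]

A $\sigma$-semistable object of phase $\theta$ has $W$-charge on the ray of $e^{i\pi\varepsilon\theta}$. Take $\psi'=\psi+1$ in \eqref{eq-window}, and note that $\alpha(\psi+1)=\alpha(\psi)+1$. By Lemma \ref{lem-dense}, we have $\sin\pi(\varepsilon\theta-\psi)\ge0$ for all $\theta$ in the interval $[\beta(\psi),\alpha(\psi)+1]$, which has positive length. So $\theta\mapsto\varepsilon\theta-\psi$ maps this interval into $[2m,2m+1]$ for some integer $m$. Put $n(\psi)=2m$ if $\varepsilon=1$, and $n(\psi)=-2m-1$ if $\varepsilon=-1$. In both cases,
\begin{equation}\label{eq-n}
\alpha(\psi)\le\varepsilon\psi+n(\psi)\le\beta(\psi).
\end{equation}

We now show that $n(\psi)$ is constant. Let $\psi'=\psi+\delta$ with $0<\delta<1-\gamma$. By \eqref{eq-window} and Lemma \ref{lem-dense}, the points $e^{i\pi\varepsilon\theta}$ with $\beta(\psi)<\theta<\alpha(\psi')$ lie on an arc of length $\pi\delta$. Hence $\alpha(\psi')\le\beta(\psi)+\delta$. It follows that the intervals $[\alpha(\psi),\beta(\psi)]$ and $[\alpha(\psi'),\beta(\psi')]$ both lie in $[\alpha(\psi),\alpha(\psi)+2\gamma+\delta]$. Then \eqref{eq-n} gives
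\[
|n(\psi')-n(\psi)|\le2\gamma+2\delta<2 .
\]
These two integers have the same parity, so they are equal. The claim follows.

\medskip
For arbitrary $\tau$, write $W=L\circ Z$ with $L\colon\CC\to\CC$ real-linear.

\textbf{Case 1: $\det L<0$.} After acting on $\tau$ by $\GL$, we have $W=\overline Z$. The claim gives $\alpha(\psi)\le n-\psi$ for all $\psi$. This is impossible, since $\alpha$ is non-decreasing.

\textbf{Case 2: $\det L=0$.} The map $L$ is a limit of maps with negative determinant. By Theorem \ref{thm-bri}(1), some stability condition near $\tau$ falls under Case 1. So this case is impossible too.

\textbf{Case 3: $\det L>0$.} After acting by $\GL$, we have $W=Z$. After a further even shift, the claim holds with $n=0$. Then $\alpha(\psi)\ge\psi-\gamma$ and $\beta(\psi)\le\psi+\gamma$ for all $\psi$. An object of $\cQ(\psi)$ lies in $\cQ(\le\psi)$ and in $\cQ(>\psi')$ for all $\psi'<\psi$. Thus
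\[
\cQ(\psi)\subset\cP([\psi-\gamma,\psi+\gamma]),
\]
and $\tau=\sigma$ by Theorem \ref{thm-bri}(2).

\medskip
So $\Stab(\cD)$ is a single orbit. The action on it is free because $Z$ is an isomorphism over $\RR$, and hence the orbit is $\GL\cong\CC\times\HH$. In particular, $S\cdot\tau\in\tau\cdot\GL$ for every $\tau$. The last assertion now follows from Lemma \ref{lem-euler}(2).
\end{proof}

Since $\gamma=\frac{d-1}2$, this completes the proof of Theorem \ref{intro-main}.

\subsection{Applications to Kuznetsov components}

\begin{corollary}\label{cor-Ku}
Let $X$ be any variety in the table of Section \ref{sec-Ku}.
\begin{enumerate}
\item The non-trivial t-structures on $\Ku(X)$ are precisely the tilts of hearts of Serre-invariant stability conditions.
\item $\Ku(X)$ is semiorthogonally indecomposable, and $\Stab(\Ku(X))\cong\CC\times\HH$.
\item If $X$ is a cubic threefold, quartic double solid or Gushel--Mukai threefold, then $\homdim(\tau)\le2$ for every $\tau\in\Stab(\Ku(X))$, as conjectured in \cite{FLM}.
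\end{enumerate}
\end{corollary}

\begin{proof}
Each $\cP((\psi,\psi+1])$ is the heart of a stability condition in $\sigma\cdot\GL$. So (1) and (2) follow from Proposition \ref{prop-examples} and Theorem \ref{intro-main}. In (3), the relations in the table give $d=\frac53$ or $d=2$. Thus $\gldim(\sigma)\le2$ by Lemma \ref{lem-euler}(2), and this bound holds on the whole orbit of $\sigma$.
\end{proof}

\begin{corollary}\label{cor-all}
Let $X$ be a Fano threefold of Picard rank one, either of index two or of index one and genus $g\ge6$. Then $\Stab(\Ku(X))\cong\CC\times\HH$.
\end{corollary}

\begin{proof}
We use the definitions and equivalences collected in \cite{Kuz09} and \cite[Section 6]{BLMS}. For index two and degree $4$, and for $g=7,9,10$, the category $\Ku(X)$ is the derived category of a curve of genus at least two. The assertion is then due to Macr\`i \cite{Mac}. For index two and degree $5$, and for $g=12$, it is the derived category of the Kronecker quiver with three arrows, and the assertion is proved in \cite{DK}. For $g=8$, it is the Kuznetsov component of a cubic threefold. This case and all remaining ones are covered by Corollary \ref{cor-Ku}.
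\end{proof}

Proposition \ref{prop-morse} applies to all positive integers $c$, with $k=2-c$, as soon as $\gldim(\sigma)<3$. When there are classes with $\chi(v,v)>0$, however, it no longer confines t-structures to a bounded neighbourhood of $\sigma$, as the powers of a spherical twist on a K3 surface show. We leave open whether the topological conclusion survives.

\begin{question}\label{question}
Let $\cD$ be an admissible category with a stability condition of global dimension less than three. Is $\Stab(\cD)$ connected and contractible? Does this hold at least for the Kuznetsov component of a quartic threefold?
\end{question}

\begin{thebibliography}{99}
\small

\bibitem{AT} N.~Addington and R.~Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. 163 (2014).

\bibitem{ALT} A.~Aravena, P.~Liu and J.~Tevelev, \emph{Gepner stability conditions on hypersurface categories}, arXiv:2611.05350.

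\bibitem{BB} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).

\bibitem{BLMS} A.~Bayer, M.~Lahoz, E.~Macr\`i and P.~Stellari, \emph{Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem{BVdB} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem{Bri} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem{DK} G.~Dimitrov and L.~Katzarkov, \emph{Bridgeland stability conditions on wild Kronecker quivers}, Adv. Math. 352 (2019).

\bibitem{FLM} C.~Fan, Z.~Liu and S.~Ma, \emph{Stability manifolds of Kuznetsov components of prime Fano threefolds}, arXiv:2310.16950.

\bibitem{FP} S.~Feyzbakhsh and L.~Pertusi, \emph{Serre-invariant stability conditions and Ulrich bundles on cubic threefolds}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

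\bibitem{GKR} A.~Gorodentsev, S.~Kuleshov and A.~Rudakov, \emph{t-stabilities and t-structures on triangulated categories}, Izv. Math. 68 (2004).

\bibitem{HRS} D.~Happel, I.~Reiten and S.~Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996).

\bibitem{HMS} D.~Huybrechts, E.~Macr\`i and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).

\bibitem{HT} D.~Huybrechts and R.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

\bibitem{IQ} A.~Ikeda and Y.~Qiu, \emph{$q$-stability conditions on Calabi--Yau-$\mathbb{X}$ categories}, Compos. Math. 159 (2023).

\bibitem{JLLZ} A.~Jacovskis, X.~Lin, Z.~Liu and S.~Zhang, \emph{Categorical Torelli theorems for Gushel--Mukai threefolds}, J. Lond. Math. Soc. 109 (2024).

\bibitem{Kuz09} A.~Kuznetsov, \emph{Derived categories of Fano threefolds}, Proc. Steklov Inst. Math. 264 (2009).

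\bibitem{Kuz19} A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. 753 (2019).

\bibitem{KP} A.~Kuznetsov and A.~Perry, \emph{Derived categories of Gushel--Mukai varieties}, Compos. Math. 154 (2018).

\bibitem{LLPZ} C.~Li, Y.~Lin, L.~Pertusi and X.~Zhao, \emph{Higher dimensional moduli spaces on Kuznetsov components of Fano threefolds}, arXiv:2406.09124.

\bibitem{Lie} M.~Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).

\bibitem{Liu} P.~Liu, \emph{Stability conditions and moduli spaces on the Kuznetsov component of cubic fivefolds}, preprint, 2025.

\bibitem{Mac} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. 14 (2007).

\bibitem{Nor} A.~Nordskova, \emph{Disconnected $\mathrm{Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem{Oka} S.~Okada, \emph{Stability manifold of $\PP^1$}, J. Algebraic Geom. 15 (2006).

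\bibitem{Ouc} G.~Ouchi, \emph{Connected components of spaces of stability conditions on twisted K3 surfaces}, arXiv:2612.44494.

\bibitem{PPZ} A.~Perry, L.~Pertusi and X.~Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).

\bibitem{PR} L.~Pertusi and E.~Robinett, \emph{Stability conditions on Kuznetsov components of Gushel--Mukai threefolds and Serre functor}, Math. Nachr. 296 (2023).

\bibitem{PY} L.~Pertusi and S.~Yang, \emph{Some remarks on Fano three-folds of index two and stability conditions}, Int. Math. Res. Not. (2022).

\bibitem{Pol} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem{Wu} D.~Wu, \emph{Construction of stability conditions on some Kuznetsov components}, arXiv:2611.02388.

\end{thebibliography}

\end{document}
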